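# The pseudo-arc is the universal minimal flow of its homeomorphism group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the group of homeomorphisms of the pseudo-arc $P$ fixing a point is extremely amenable. Hence the universal minimal flow of $\operatorname{Homeo}(P)$ is $P$ itself, which answers a question asked by Uspenskij in 2000. The main step is an approximate Ramsey theorem for maps of $P$ onto an interval. We also show that, when $\operatorname{Homeo}(P)$ carries the permutation topology, its universal minimal flow is the closure of the set of ultrafilter orders of Marciszewski, Ścisłowska and Vejnar, and we answer three of their questions.

## 1. Introduction

A *flow* of a topological group is a continuous action on a nonempty compact Hausdorff space. It is *minimal* if every orbit is dense. The *universal minimal flow* is the unique minimal flow that maps continuously and equivariantly into every flow. The group is *extremely amenable* if every flow has a fixed point. Homeomorphism groups carry the topology of uniform convergence unless we say otherwise.

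A chainable continuum is approximated by finite chains of open sets, and each chain is linearly ordered. Marciszewski, Ścisłowska and Vejnar [MSV] studied what remains of these orders in the limit along an ultrafilter. On an arc exactly two orders remain, and by a theorem of Pestov [Pe1] they form the universal minimal flow of $\operatorname{Homeo}([0,1])$. We determine the universal minimal flow for the generic chainable continuum, the pseudo-arc $P$. This is the unique nondegenerate hereditarily indecomposable chainable continuum.

### Previous work

Pestov [Pe1] proved that the universal minimal flow of $\operatorname{Homeo}_+(S^1)$ is the circle. Uspenskij [Us] showed that the action on a universal minimal flow is never 3-transitive, which rules out the analogous statement for higher-dimensional manifolds. He asked whether it holds for the pseudo-arc. The problem is restated in [Pe2, Question 24], [BK] and [GTZ]. In July 2026, Boroński and Kwiatkowska [BoK] recorded it as an open conjecture and noted that even the metrizability of the flow was unknown.

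The universal minimal flow of the homeorphism group has been computed for the Cantor set [GW], the Lelek fan [BK], generalized Ważewski dendrites [Kw] and the universal Knaster continuum [Iy1]. It is non-metrizable for closed manifolds of dimension at least two, the Hilbert cube and the Menger curve [GTZ, BCV]. It is also non-metrizable for close relatives of $P$: the universal Knaster continuum [Iy1] and all pseudo-solenoids [Iy2, BoK].

### Results

Fix $p\in P$. Put $G=\operatorname{Homeo}(P)$ and $H=\{g\in G:gp=p\}$.

**Theorem A.** *The group $H$ is extremely amenable. The universal minimal flow of $G$ is the evaluation action on $P$.*

**Corollary B.**

1. *Up to isomorphism, the only minimal $G$-flows are a point and $P$.*
2. *The flow $P$ is strongly proximal, so it is the Furstenberg boundary of $G$.*
3. *For each integer $n\ge1$, the universal minimal flow of $\operatorname{Homeo}(P^n)$ is $P^n\times\operatorname{Sym}(n)$.*

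Theorem A rests on the following Ramsey theorem. Write $I=[0,1]$. Let $S$ be the space of continuous surjections $f:P\to I$ with $f(p)=0$, with the supremum distance. Let $\mathcal M$ be the set of continuous surjections $\gamma:I\to I$ with $\gamma(0)=0$. We often write composition as juxtaposition.

**Theorem C.** *Let $c$ be any colouring of $S$ with finitely many colours, let $\Gamma\subseteq\mathcal M$ be finite, and let $\varepsilon>0$. There are $f\in S$ and a colour class $C$ such that $\operatorname{dist}(\gamma f,C)<\varepsilon$ for all $\gamma\in\Gamma$.*

Thus no orders appear in the universal minimal flow for the uniform topology. They do appear for a finer topology. Let $G_{\rm perm}$ be $G$ with the topology in which the pointwise stabilizers of finite sets form a base at the identity. Call a linear order on $P$ *convex* if every subcontinuum is order-convex.

**Theorem D.**

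1. *The closure in $2^{P\times P}$ of the set of ultrafilter orders on $P$ is the space of all convex orders. This space is the universal minimal flow of $G_{\rm perm}$.*
2. *Some ultrafilter order on $P$ has two consecutive points. Consequently Questions 9.1, 9.2 and 9.3 of [MSV] have negative answers.*

### Method

The pseudo-arc maps onto every finite wedge of copies of itself. So a finite word whose letters are maps $(P,p)\to(I,0)$ can be read as a single such map. Moreover, every letter factors approximately through every $\gamma\in\mathcal M$. The alphabet is not compact, and we use nested finite alphabets, with many more letters of small norm than of large norm. The Graham–Rothschild theorem makes the colour of a word depend only on the sizes of these alphabets. Ramsey's theorem then removes the dependence on the sizes.

The passage from Ramsey statements to flows follows the pattern of [KPT]; see [Iy2] for an approximate version for homeomorphism groups. Sorting letters by norm and shrinking them to obtain rigid surjections is an idea used for Banach spaces in [BLLM]. Theorem C is in the spirit of Gowers' theorem on $c_0$ [Go].

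## 2. Pointed maps on the pseudo-arc

Fix a compatible metric $d\le1$ on $P$. The metric $d(g,g')=\max_x d(gx,g'x)$ on $G$ is right-invariant. A nondegenerate continuum is chainable exactly when it admits maps onto an arc with arbitrarily small fibres [Na].

The proof of Theorem A uses four known facts about $P$.

- **(F1)** $G$ acts transitively on $P$ (Bing [Bi]).
- **(F2)** For each $x\in P$, the map $G\to P$, $g\mapsto gx$, is open (Effros [Ef], together with (F1)). So if $x_n\to x$, there are $u_n\to1$ in $G$ with $u_nx=x_n$.
- **(F3)** Every chainable continuum is a continuous image of $P$ (Mioduszewski [Mi]; see also [IS]).
- **(F4)** If $f,f':P\to I$ are continuous surjections and $\varepsilon>0$, there is $g\in G$ with $\|fg-f'\|<\varepsilon$ (Irwin and Solecki [IS]).

Let
$$E=\{f\in C(P,I):f(p)=0\}.$$
Since $P$ is connected, $f(P)=[0,\|f\|]$ for $f\in E$. In particular, $S=\{f\in E:\|f\|=1\}$.

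Part (a) of the next lemma is known from the counterexample to Wood's conjecture [Ka, Ra], and parts (b) and (c) are standard. We include proofs.

**Lemma 2.1.**

(a) *If $f,f'\in E$, $\|f\|=\|f'\|$ and $\varepsilon>0$, there is $h\in H$ with $\|fh-f'\|<\varepsilon$.*

(b) *For each $\delta>0$ there are $\pi\in S$ and $\eta>0$ such that $|\pi x-\pi x'|\le\eta$ implies $d(x,x')<\delta$.*

(c) *Given $f_1,\dots,f_m\in S$ and $\varepsilon>0$, there are $\rho\in S$ and $\gamma_1,\dots,\gamma_m\in\mathcal M$ with $\|f_i-\gamma_i\rho\|<\varepsilon$ for all $i$.*

*Proof.* (a) The case of norm zero is trivial, so by scaling assume $f,f'\in S$. Replacing $f$ by $\max(f,\eta\,d(\cdot,p))$ changes it by at most $\eta$. We may therefore assume that $f^{-1}(0)=\{p\}$.

By (F4), choose $g_n\in G$ with $fg_n\to f'$ uniformly. Then $f(g_np)\to0$, so $g_np\to p$. By (F2), choose $u_n\to1$ with $u_np=g_np$. Then $h_n=u_n^{-1}g_n\in H$, and
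$$\|fh_n-fg_n\|=\|fu_n^{-1}-f\|\to0.$$

(b) Take continuous surjections $\rho_n:P\to I$ with fibres of diameter less than $1/n$, and points $x_n$ with $\rho_n(x_n)=0$. Passing to a subsequence, assume that $(x_n)$ converges. By (F1) and (F2) there is a convergent sequence $(g_n)$ in $G$ with $g_np=x_n$. The maps $g_n^{-1}$ are equicontinuous. So for large $n$, the fibres of $\pi=\rho_ng_n\in S$ have diameter less than $\delta$. Compactness gives $\eta$.

(c) Assume $\varepsilon<1$. By (b) and uniform continuity, there are $\rho\in S$ and $n$ such that $|\rho x-\rho x'|\le1/n$ implies $|f_ix-f_ix'|<\varepsilon/2$ for all $i$. Choose $x_j\in\rho^{-1}(j/n)$ for $0\le j\le n$, with $x_0=p$.

Let $\gamma_i'$ be the piecewise linear interpolation of the values $\gamma_i'(j/n)=f_i(x_j)$. Then $\|f_i-\gamma_i'\rho\|<\varepsilon/2$, so $1-\varepsilon/2<\|\gamma_i'\|\le1$. Take $\gamma_i=\gamma_i'/\|\gamma_i'\|$. ∎

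For $\gamma\in\mathcal M$ and $s\in I$, put
$$t_\gamma(s)=\min\{t:\gamma(t)=s\}.$$
By the intermediate value theorem, $t_\gamma$ is strictly increasing, $t_\gamma(0)=0$, and $\gamma([0,t_\gamma(s)])=[0,s]$.

**Lemma 2.2.** *Let $\gamma\in\mathcal M$ and $s\in I$.*

(a) *If $b\in E$ and $\|b\|\le t_\gamma(s)$, then $\|\gamma b\|\le s$.*

(b) *If $a\in E$, $\|a\|\le s$ and $\varepsilon>0$, there is $b\in E$ with $\|b\|\le t_\gamma(s)$ and $\|\gamma b-a\|<\varepsilon$.*

*Proof.* Part (a) is immediate. For (b), take any $b_0\in E$ of norm $t_\gamma(\|a\|)$. Then $\|\gamma b_0\|=\|a\|$. Lemma 2.1(a) gives $h\in H$ with $\|\gamma b_0h-a\|<\varepsilon$. Put $b=b_0h$. ∎

**Lemma 2.3.** *There are continuous surjections $\sigma_n:P\to P$, $n\ge1$, fixing $p$, such that the sets $\{x:\sigma_n(x)\ne p\}$ are pairwise disjoint.*

*Proof.* Let $W$ consist of two copies of $P$ glued at $p$. Take $\pi$ from Lemma 2.1(b), and use $\pi$ on one copy and $-\pi$ on the other. This gives maps of $W$ onto $[-1,1]$ with arbitrarily small fibres, so $W$ is chainable.

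By (F3) and (F1), some continuous surjection $P\to W$ sends $p$ to the gluing point. Compose it with the two maps $W\to P$ that collapse one of the copies. We obtain continuous surjections $\alpha,\beta:P\to P$, fixing $p$, such that for every $x$ either $\alpha x=p$ or $\beta x=p$.

Put $\sigma_n=\alpha\beta^{n-1}$. If $\sigma_nx\ne p$, then $\beta^nx=p$, and so $\sigma_mx=p$ for all $m>n$. ∎

Write $[N]=\{1,\dots,N\}$. A *word* of length $|w|=N$ is a function $w:[N]\to E$. Its values are its *letters*. Define
$$\langle w\rangle=\sum_{n=1}^N w(n)\circ\sigma_n,$$
and let $\gamma w$ be the word $n\mapsto\gamma\circ w(n)$. At each point of $P$, at most one $\sigma_n$ takes a value other than $p$. Hence $\langle w\rangle\in E$. For the same reason, for $\gamma\in\mathcal M$ and words $w,w'$ of equal length,
$$
\|\langle w\rangle\|=\max_n\|w(n)\|,\qquad
\|\langle w\rangle-\langle w'\rangle\|=\max_n\|w(n)-w'(n)\|,\qquad
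\gamma\langle w\rangle=\langle\gamma w\rangle. \tag{1}
$$

## 3. Proof of Theorem C

A surjection $r:[L]\to[l]$ is *rigid* if $x\mapsto\min r^{-1}(x)$ is increasing. Compositions of rigid surjections are rigid. We use the Graham–Rothschild theorem [GR] in the following form.

**(GR)** *For all $L$ and $q$ there is $N$ with this property. For every $q$-colouring of the rigid surjections $[N]\to[l]$, $l\le L$, there is a rigid surjection $v:[N]\to[L]$ such that, for each $l\le L$, the colour of $r\circ v$ is the same for all rigid surjections $r:[L]\to[l]$.*

The usual statement (see [So, §2]) treats one value of $l$. Applying it $L$ times gives (GR).

Fix $c$, $\Gamma\neq\varnothing$ and $\varepsilon$ as in Theorem C. Fix also $e\in S$ and a positive integer $k$ with $2/k<\varepsilon$.

### Step 1. Levels

List the number $1$ and the numbers $t_\gamma(j/k)$, for $\gamma\in\Gamma$ and $0\le j<k$, as
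$$0=\tau_0<\tau_1<\dots<\tau_m=1.$$
Each $\gamma\in\Gamma$ determines indices
$$0=i_0^\gamma<i_1^\gamma<\dots<i_k^\gamma=m,$$
where $\tau_{i_j^\gamma}=t_\gamma(j/k)$ for $j<k$. We omit the superscript when $\gamma$ is clear. For $1\le j\le k$ the following hold.

- **(L1)** If $b\in E$ and $\|b\|\le\tau_{i_j}$, then $\|\gamma b\|\le j/k$.
- **(L2)** If $a\in E$ and $\|a\|\le j/k$, there is $b\in E$ with $\|b\|\le\tau_{i_{j-1}}$ and $\|\gamma b-a\|<\varepsilon$.

Statement (L1) is Lemma 2.2(a) when $j<k$, and is trivial when $j=k$. For (L2), apply Lemma 2.2(b), with error $1/k$, to the function $\min(a,(j-1)/k)$. This function is within $1/k$ of $a$.

### Step 2. Two families of words

Define finite sets $U_n,V_n\subseteq E$ recursively, starting with $U_1=\{0,e\}$. Given $U_n$, let $V_n$ consist of $0$, $e$, and one witness $b$ to (L2) for each triple $(\gamma,j,a)\in\Gamma\times[k]\times U_n$ with $\|a\|\le j/k$. Then put
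$$U_{n+1}=U_n\cup\{\gamma b:\gamma\in\Gamma,\ b\in V_n\}.$$
Thus
$$\gamma b\in U_n\quad\text{whenever }\gamma\in\Gamma,\ b\in V_\nu\text{ and }\nu<n. \tag{2}$$

For each $n\ge1$, fix the following words.

- For $1\le j\le k$, the word $A_j[n]$ lists the set $\{a\in U_n:\|a\|\le j/k\}$ without repetition.
- For $0\le i\le m$, the word $B_i[n]$ consists of $|U_n|$ consecutive copies of a repetition-free list of $\{b\in V_n:\|b\|\le\tau_i\}$.

These words are nonempty, since each contains the letter $0$. For sets of positive integers $\mathbf n=\{n_1>\dots>n_k\}$ and $\boldsymbol\nu=\{\nu_0>\dots>\nu_m\}$, form the concatenations
$$A_{\mathbf n}=A_1[n_1]\cdots A_k[n_k],\qquad B_{\boldsymbol\nu}=B_0[\nu_0]\cdots B_m[\nu_m].$$
We call the factors *blocks*. Both words contain the letter $e$ in their last block.

**Claim.** *Let $B$ be $B_{\boldsymbol\nu}$ followed by any finite number of letters $0$. Let $\gamma\in\Gamma$, put $n_j=\nu_{i_{j-1}^\gamma}$ for $1\le j\le k$, and let $A=A_{\mathbf n}$. Then there is a rigid surjection $r:[\,|B|\,]\to[\,|A|\,]$ such that*
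$$\|\gamma B(y)-A(r(y))\|<\varepsilon\quad\text{for every position }y. \tag{3}$$

*Proof.* Count the extra zeros as part of the last block of $B$. Then every letter in block $i$ of $B$ belongs to $V_{\nu_i}$ and has norm at most $\tau_i$.

We first define a map $\iota$ from the positions of $A$ to the positions of $B$. Suppose that $x$ is the $s$-th position in block $j$ of $A$, so that $s\le|U_{n_j}|$. The set $V_{n_j}$ contains a witness $b$ to (L2) for $(\gamma,j,A(x))$. This letter occurs in each of the $|U_{n_j}|$ copies that make up block $i_{j-1}$ of $B$. Let $\iota(x)$ be its position in the $s$-th copy.

The map $\iota$ is strictly increasing. Since $\tau_0=0$, each copy in block $0$ of $B$ is the single letter $0$. Hence $\iota(1)=1$.

Put $r(\iota(x))=x$. Then (3) holds on the range of $\iota$. For $y$ outside that range there are two cases.

*Case 1: $y$ lies in block $0$.* Put $r(y)=1$. Since $B(y)=0=B(1)$, inequality (3) at $y$ is the same as at position $1$. Also $\iota(r(y))=1<y$.

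*Case 2: $y$ lies in block $i\ge1$.* Let $j$ be the unique index with $i_{j-1}<i\le i_j$, and write $b=B(y)$. By (L1), $\|\gamma b\|\le j/k$. Since $\nu_i<\nu_{i_{j-1}}=n_j$, statement (2) gives $\gamma b\in U_{n_j}$. So $\gamma b$ occurs in block $j$ of $A$. Let $r(y)$ be its position there. The left side of (3) is then zero. Moreover $\iota(r(y))$ lies in block $i_{j-1}$ of $B$, so $\iota(r(y))<y$.

It follows that $r$ is surjective and that $\min r^{-1}(x)=\iota(x)$ for every $x$. Hence $r$ is rigid. ∎

### Step 3. Stabilizing the colour

Let $q$ be the number of colours of $c$. By the finite Ramsey theorem, choose $R$ such that every $q$-colouring of the $k$-element subsets of $[R]$ has a homogeneous set of size $m+1$.

Let $\mathcal A$ be the finite set of words $A_{\mathbf n}$ with $\mathbf n\subseteq[R]$. Choose $L$ at least as large as the lengths of all these words and of all the words $B_{\boldsymbol\nu}$ with $\boldsymbol\nu\subseteq[R]$. Take $N$ from (GR) for $L$ and $q^{|\mathcal A|}$ colours.

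Colour each rigid surjection $u:[N]\to[l]$, $l\le L$, by the tuple
$$\big(c(\langle A\circ u\rangle):A\in\mathcal A,\ |A|=l\big).$$
This is defined because $A\circ u$ contains the letter $e$, so $\langle A\circ u\rangle\in S$. By (GR), there are a rigid surjection $v:[N]\to[L]$ and colours $\chi(\mathbf n)$ such that
$$c(\langle A_{\mathbf n}\circ r\circ v\rangle)=\chi(\mathbf n) \tag{4}$$
for every $k$-element set $\mathbf n\subseteq[R]$ and every rigid surjection $r:[L]\to[\,|A_{\mathbf n}|\,]$.

Choose $\boldsymbol\nu\subseteq[R]$ of size $m+1$ such that $\chi$ has a constant value $\chi_0$ on its $k$-element subsets. Extend $B_{\boldsymbol\nu}$ by zeros to a word $B$ of length $L$, and put
$$f=\langle B\circ v\rangle\in S.$$

Given $\gamma\in\Gamma$, take $\mathbf n\subseteq\boldsymbol\nu$ and $r$ from the Claim. By (1) and (3),
$$\|\gamma f-\langle A_{\mathbf n}\circ r\circ v\rangle\|<\varepsilon.$$
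By (4), the function $\langle A_{\mathbf n}\circ r\circ v\rangle$ has colour $\chi_0$. This proves Theorem C. ∎

## 4. Proof of Theorem A

Let $Y$ be an $H$-flow. Let $F\subseteq H$ be a finite set containing $1$, let $\Phi:Y\to\mathbb R^l$ be continuous, and let $\varepsilon>0$. Give $\mathbb R^l$ the maximum norm. We show that the closed set
$$Z(F,\Phi,\varepsilon)=\{y\in Y:|\Phi(gy)-\Phi(y)|\le3\varepsilon\text{ for all }g\in F\}$$
is nonempty.

Fix $y_0\in Y$. By compactness of $Y$, there is $\delta>0$ such that $|\Phi(uy)-\Phi(y)|<\varepsilon$ for all $y\in Y$ and all $u\in H$ with $d(u,1)<\delta$. Since $d$ is right-invariant, Lemma 2.1(b) gives $\pi\in S$ and $\eta>0$ such that, for $g,g'\in H$,
$$\|\pi g-\pi g'\|\le4\eta\quad\Longrightarrow\quad|\Phi(gy_0)-\Phi(g'y_0)|<\varepsilon. \tag{5}$$

For each $f\in S$, use Lemma 2.1(a) to choose $k_f\in H$ with $\|\pi k_f-f\|<\eta$. Partition $\Phi(Y)$ into finitely many sets of diameter less than $\varepsilon$. Colour $f$ by the set containing $\Phi(k_fy_0)$. Now make three choices.

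1. By Lemma 2.1(c), choose $\rho\in S$ and $\gamma_g\in\mathcal M$ with $\|\pi g-\gamma_g\rho\|<\eta$ for all $g\in F$.
2. By Theorem C, choose $f\in S$ and functions $f_g\in S$, $g\in F$, such that the $f_g$ all have the same colour and $\|\gamma_gf-f_g\|<\eta$.
3. By Lemma 2.1(a), choose $h\in H$ with $\rho h$ so close to $f$ that $\|\gamma_g\rho h-\gamma_gf\|<\eta$ for all $g\in F$.

For $g\in F$, consecutive terms of the sequence
$$\pi gh,\quad\gamma_g\rho h,\quad\gamma_gf,\quad f_g,\quad\pi k_{f_g}$$
are within $\eta$ of each other. By (5), $|\Phi(ghy_0)-\Phi(k_{f_g}y_0)|<\varepsilon$. Since $f_g$ and $f_1$ have the same colour, we get
$$|\Phi(ghy_0)-\Phi(hy_0)|<3\varepsilon.$$
Thus $hy_0\in Z(F,\Phi,\varepsilon)$.

Every finite intersection of sets $Z(F,\Phi,\varepsilon)$ contains another set of this form. So all these sets have a common point. That point is fixed by $H$, because continuous real functions separate the points of $Y$. Hence $H$ is extremely amenable.

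Now let $Y$ be a $G$-flow, and let $y\in Y$ be fixed by $H$. By (F1), the formula $gp\mapsto gy$ defines an equivariant map $P\to Y$. It is continuous by (F2). The flow $P$ is minimal by (F1), so it is the universal minimal flow of $G$. ∎

## 5. Proof of Corollary B

(1) By Theorem A, every minimal flow is the quotient of $P$ by a closed invariant equivalence relation. It suffices to show that the orbit of every pair $(x,x')$ of distinct points is dense in $P^2$. Put
$$f_{x,x'}(u)=\frac{d(u,x)}{d(u,x)+d(u,x')}.$$
This function maps $P$ onto $I$. It takes the value $0$ only at $x$, and the value $1$ only at $x'$. Given $z\ne z'$, (F4) provides $g_n\in G$ with $f_{z,z'}g_n\to f_{x,x'}$. Evaluating at $x$ and $x'$ gives $g_nx\to z$ and $g_nx'\to z'$.

(2) Strong proximality means that the orbit closure of every Borel probability measure $\mu$ contains a point mass. Take $f\in S$ with $f^{-1}(0)=\{p\}$. The disjointness in Lemma 2.3 gives $\int f\sigma_n\,d\mu\to0$. By (F4), choose $g_n\in G$ with $\|fg_n-f\sigma_n\|<1/n$. Then $\int fg_n\,d\mu\to0$, so $(g_n)_*\mu\to\delta_p$. By Theorem A, $P$ is therefore the universal minimal strongly proximal flow, that is, the Furstenberg boundary.

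(3) Bellamy and Kennedy [BeK] proved that every homeomorphism of $P^n$ is a product of homeomorphisms of the factors composed with a permutation of the coordinates. So $\operatorname{Homeo}(P^n)=G^n\rtimes\operatorname{Sym}(n)$. The subgroup $G^n$ is closed and of finite index, hence open.

This group acts transitively on $P^n\times\operatorname{Sym}(n)$, and the orbit maps are open by (F2). The stabilizer of $((p,\dots,p),1)$ is $H^n$. A finite product of extremely amenable groups is extremely amenable, so the last paragraph of Section 4 applies. ∎

## 6. Ultrafilter orders: proof of Theorem D

We recall the definition from [MSV], where the idea is credited to J. Różycki. For an open chain $D=(d_1,\dots,d_l)$ covering $P$, write $x\le_Dy$ if $x\in d_i$ and $y\in d_j$ for some $i\le j$. Take such chains $D_n$ with mesh tending to zero, and a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. The associated *ultrafilter order* is
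$$x\le y\iff\{n:x\le_{D_n}y\}\in\mathcal U.$$
It is a linear order, and it is convex by [MSV, Lemma 4.2].

Let $\mathrm{CO}$ be the set of convex orders. It is closed in $2^{P\times P}$. It is a $G_{\rm perm}$-flow under the action
$$x\,(g{<})\,y\iff g^{-1}x<g^{-1}y.$$
The ultrafilter orders form a nonempty invariant subset.

We use the following standard facts [Mo, Na]. Subcontinua of $P$ that meet are nested. Every nondegenerate subcontinuum is a pseudo-arc. It is partitioned into uncountably many composants, where the composant of a point is the union of the proper subcontinua containing it. Each of its points lies in a nondegenerate proper subcontinuum.

We also use Lehner's extension theorem [Le].

- **(F5)** Let $K,K'$ be pseudo-arcs. Let $K_1,\dots,K_n$ be proper subcontinua in distinct composants of $K$, and let $K_1',\dots,K_n'$ be proper subcontinua in distinct composants of $K'$. Any homeomorphisms $K_i\to K_i'$ extend simultaneously to a homeomorphism $K\to K'$.

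Singletons may be allowed in (F5): enlarge them to nondegenerate proper subcontinua and use (F1).

An *ordered tree* is a finite rooted tree with a linear order on the children of each node. An *embedding* is an injection preserving the root, meets and the induced lexicographic order. Leeb's theorem, as stated in [So, §2], says the following.

- **(F6)** For ordered trees $T_1,T$ and any finite number of colours, there is an ordered tree $V$ with this property. For every colouring of the embeddings $T_1\to V$, there is an embedding $\psi:T\to V$ such that all the maps $\psi\varphi$, with $\varphi:T_1\to T$ an embedding, have the same colour.

By iteration, (F6) holds for finitely many trees $T_i$ and colourings at once.

Let $K(x,y)$ be the smallest subcontinuum of $P$ containing $x$ and $y$. For a nonempty finite set $F\subseteq P$, put
$$T(F)=\{P\}\cup\{K(x,y):x,y\in F\}.$$
Under reverse inclusion this is a tree with root $P$, whose leaves are the singletons of $F$. The meet of two nodes is the smallest subcontinuum containing both. Distinct children of a node $K$ therefore lie in distinct composants of $K$.

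A convex order makes $T(F)$ an ordered tree, since the children of a node are disjoint convex sets. This structure depends only on the restriction of the order to $F$. That restriction is the lexicographic order on the leaves.

**Lemma 6.1.** *Let $<$ be a convex order and $V$ an ordered tree. There are points $x_v\in P$, $v\in V$, with the following property. For every nonempty finite $F\subseteq P$, every ordered-tree structure on $T(F)$ and every embedding $\varphi:T(F)\to V$, the map*
$$\widehat\varphi:F\to P,\qquad\widehat\varphi(z)=x_{\varphi(\{z\})},$$
*is increasing from the lexicographic order to $<$, and extends to an element of $G$.*

*Proof.* Choose nondegenerate continua $K_v$ recursively, starting with $P$ at the root. To the children of $v$ assign proper subcontinua in distinct composants of $K_v$, indexed in $<$-increasing order. Pick $x_v\in K_v$.

If $v,w$ are incomparable, then $K(x_v,x_w)=K_{v\wedge w}$, and $x_v,x_w$ are ordered as $v,w$ are. So $\widehat\varphi$ is increasing and induces a tree isomorphism $K\mapsto K'$ from $T(F)$ onto $T(\widehat\varphi F)$. Working from the leaves towards the root, (F5) gives homeomorphisms $K\to K'$ that extend $\widehat\varphi$ on $F\cap K$. At the root we obtain an element of $G$. ∎

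### Minimality and density

Let ${<},{\prec}\in\mathrm{CO}$, and let $F$ be finite and nonempty. Order $T(F)$ using $\prec$, and apply Lemma 6.1 with $V=T(F)$ and $\varphi=\mathrm{id}$. We obtain $g\in G$ such that $g^{-1}{<}$ agrees with $\prec$ on $F$. Thus $\mathrm{CO}$ is minimal. In particular, the ultrafilter orders are dense in it.

### Universality

Fix ${<}\in\mathrm{CO}$, a $G_{\rm perm}$-flow $Y$ and $y_0\in Y$. For each continuous $\Phi:Y\to\mathbb R$ and each $\varepsilon>0$, choose a nonempty finite set $F(\Phi,\varepsilon)\subseteq P$ such that $|\Phi(uy)-\Phi(y)|\le\varepsilon$ for all $y\in Y$ and all $u\in G$ fixing this set pointwise. We claim that some $y\in Y$ satisfies, for all $\Phi,\varepsilon,g,g'$,
$$g{<}\text{ and }g'{<}\text{ agree on }F(\Phi,\varepsilon)\quad\Longrightarrow\quad|\Phi(gy)-\Phi(g'y)|\le3\varepsilon. \tag{6}$$

By compactness, it suffices to treat finitely many tuples $(\Phi_i,\varepsilon_i,g_i,g_i')$ satisfying the hypothesis of (6). Put
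$$F_i=F(\Phi_i,\varepsilon_i),\qquad Q=\bigcup_i\big(g_i^{-1}F_i\cup g_i'^{-1}F_i\big).$$
Order $T(Q)$ using $<$. Order $T(F_i)$ using $g_i{<}$, or equivalently $g_i'{<}$. Then $g_i^{-1}$ and $g_i'^{-1}$ induce embeddings $\varphi_i,\varphi_i':T(F_i)\to T(Q)$.

Partition each $\Phi_i(Y)$ into finitely many sets of diameter at most $\varepsilon_i$. Take $V$ from the iterated form of (F6), for the trees $T(F_i)$ and $T(Q)$ and these numbers of colours. Take points $x_v$ from Lemma 6.1.

For each embedding $\varphi:T(F_i)\to V$, choose $k_\varphi\in G$ such that $k_\varphi^{-1}$ extends $\widehat\varphi$. Colour $\varphi$ by the set containing $\Phi_i(k_\varphi y_0)$. Let $\psi:T(Q)\to V$ be homogeneous for all these colourings, and choose $h\in G$ such that $h^{-1}$ extends $\widehat\psi$.

On $F_i$ we have $(g_ih)^{-1}=\widehat\psi\,g_i^{-1}=k_{\psi\varphi_i}^{-1}$. So $g_ihk_{\psi\varphi_i}^{-1}$ fixes $F_i$ pointwise, and
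$$|\Phi_i(g_ihy_0)-\Phi_i(k_{\psi\varphi_i}y_0)|\le\varepsilon_i.$$
The same holds for $g_i'$ and $\varphi_i'$. Since $\psi\varphi_i$ and $\psi\varphi_i'$ have the same colour, $y=hy_0$ satisfies the given instances of (6). This proves the claim.

For $y$ satisfying (6), let $Z$ be the closure of $\{(g{<},gy):g\in G\}$ in $\mathrm{CO}\times Y$. By minimality, $Z$ projects onto $\mathrm{CO}$. If $({\prec},z)$ and $({\prec},z')$ belong to $Z$, then (6) gives $|\Phi(z)-\Phi(z')|\le3\varepsilon$ for all $\Phi$ and $\varepsilon$. Hence $z=z'$. So $Z$ is the graph of a continuous equivariant map $\mathrm{CO}\to Y$. This proves Theorem D(1).

### An order with consecutive points

Fix $a,b$ in different composants of $P$. For finite $F$ containing $a$ and $b$, these two points belong to different children of the root of $T(F)$. Make these children consecutive, with the one containing $a$ first. At every other node containing $a$, put the child containing $a$ last. At every other node containing $b$, put the child containing $b$ first. Then $b$ immediately follows $a$ among the leaves.

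Apply Lemma 6.1 to any ultrafilter order, with $V=T(F)$. It shows that some ultrafilter order has $a<b$ and no point of $F$ strictly between them.

For a chain $D$ covering $P$, the set
$$O_D=\{z:z\le_Da\ \text{ or }\ b\le_Dz\}$$
is a union of links, hence open. Fix $n$, and let $D$ range over the chains of mesh less than $1/n$ with $a\le_Db$. By the preceding paragraph, the sets $(O_D)^n$ cover $P^n$. By compactness, a finite family $\mathcal D_n$ of such chains suffices.

List $\mathcal D_1,\mathcal D_2,\dots$ consecutively as a sequence $(D_j)$. Its mesh tends to zero. Any finitely many of the sets
$$N_z=\{j:z\in O_{D_j}\},\qquad z\in P,$$
have infinite intersection. Choose a nonprincipal ultrafilter containing all of them. In the resulting order, $a<b$, and every $z$ satisfies $z\le a$ or $b\le z$.

This order is not dense, and the interval $[a,b]=\{a,b\}$ contains no nondegenerate continuum. This answers Questions 9.2 and 9.3 of [MSV]. The orders defined there from inverse limit representations are always dense [MSV, §9]. So our order does not arise in that way, which answers Question 9.1. ∎

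## References

[BCV] G. Basso, A. Codenotti, A. Vaccaro, *Surfaces and other Peano continua with no generic chains*, Duke Math. J. 174 (2025), 3135–3196.

[BeK] D. P. Bellamy, J. A. Kennedy, *Factorwise rigidity of products of pseudo-arcs*, Topology Appl. 24 (1986), 197–205.

[Bi] R. H. Bing, *A homogeneous indecomposable plane continuum*, Duke Math. J. 15 (1948), 729–742.

[BK] D. Bartošová, A. Kwiatkowska, *The universal minimal flow of the homeomorphism group of the Lelek fan*, Trans. Amer. Math. Soc. 371 (2019), 6995–7027.

[BLLM] D. Bartošová, J. López-Abad, M. Lupini, B. Mbombo, *The Ramsey property for Banach spaces and Choquet simplices*, J. Eur. Math. Soc. 24 (2022).

[BoK] J. Boroński, A. Kwiatkowska, *Universal minimal flows of the homeomorphism groups of pseudo-solenoids are non-metrizable*, arXiv:2607.02138.

[Ef] E. G. Effros, *Transformation groups and C\*-algebras*, Ann. of Math. 81 (1965), 38–55.

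[Go] W. T. Gowers, *Lipschitz functions on classical spaces*, European J. Combin. 13 (1992), 141–151.

[GR] R. L. Graham, B. L. Rothschild, *Ramsey's theorem for n-parameter sets*, Trans. Amer. Math. Soc. 159 (1971), 257–292.

[GTZ] Y. Gutman, T. Tsankov, A. Zucker, *Universal minimal flows of homeomorphism groups of high-dimensional manifolds are not metrizable*, Math. Ann. 379 (2021), 1605–1622.

[GW] E. Glasner, B. Weiss, *The universal minimal system for the group of homeomorphisms of the Cantor set*, Fund. Math. 176 (2003), 277–289.

[IS] T. Irwin, S. Solecki, *Projective Fraïssé limits and the pseudo-arc*, Trans. Amer. Math. Soc. 358 (2006), 3077–3096.

[Iy1] S. Iyer, *The homeomorphism group of the universal Knaster continuum*, Israel J. Math. 271 (2026), 501–536.

[Iy2] S. Iyer, *Universal minimal flows of homeomorphism groups of continua*, arXiv:2606.20407.

[Ka] K. Kawamura, *On a conjecture of Wood*, Glasg. Math. J. 47 (2005), 1–5.

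[KPT] A. S. Kechris, V. G. Pestov, S. Todorcevic, *Fraïssé limits, Ramsey theory, and topological dynamics of automorphism groups*, Geom. Funct. Anal. 15 (2005), 106–189.

[Kw] A. Kwiatkowska, *Universal minimal flows of generalized Ważewski dendrites*, J. Symb. Log. 83 (2018), 1618–1632.

[Le] G. R. Lehner, *Extending homeomorphisms on the pseudo-arc*, Trans. Amer. Math. Soc. 98 (1961), 369–394.

[Mi] J. Mioduszewski, *A functional conception of snake-like continua*, Fund. Math. 51 (1962), 179–189.

[Mo] E. E. Moise, *An indecomposable plane continuum which is homeomorphic to each of its nondegenerate subcontinua*, Trans. Amer. Math. Soc. 63 (1948), 581–594.

[MSV] W. Marciszewski, J. Ścisłowska, B. Vejnar, *Linear orders on chainable continua*, arXiv:2510.14577.

[Na] S. B. Nadler, Jr., *Continuum Theory: An Introduction*, Marcel Dekker, 1992.

[Pe1] V. G. Pestov, *On free actions, minimal flows, and a problem by Ellis*, Trans. Amer. Math. Soc. 350 (1998), 4149–4165.

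[Pe2] V. G. Pestov, *Forty-plus annotated questions about large topological groups*, in Open Problems in Topology II, Elsevier, 2007; arXiv:math/0512564.

[Ra] F. Rambla, *A counterexample to Wood's conjecture*, J. Math. Anal. Appl. 317 (2006), 659–667.

[So] S. Solecki, *Dual Ramsey theorem for trees*, Combinatorica 43 (2023); arXiv:1502.04442.

[Us] V. V. Uspenskij, *On universal minimal compact G-spaces*, Topology Proc. 25 (2000), 301–308.
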